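\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\arabic{enumi})}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\FI}{\mathbf{FI}}
\newcommand{\OI}{\mathbf{OI}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\sym}{\mathfrak{S}}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\co}{H}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\IA}{IA}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Ind}{Ind}

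\title{Polynomial conditions and homology of the Johnson filtrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove representation stability, over the integers and in every homological degree, for all terms of the Johnson filtration, the lower central series and the derived series of $\IA_n$ and of the Torelli group. For free groups, and for the Johnson kernel, the homology groups form polynomial $\FI$-modules. In general they are finitely filtered by such modules in large rank, where the ambient $\IA$ or Torelli group acts nilpotently with a class independent of the rank. Thus the Betti numbers over any field are eventually polynomial in the rank, and the torsion eventually has bounded exponent. We deduce that the nilpotent congruence subgroups of $\Aut(F_n)$ also have polynomial homology.
\end{abstract}

\tableofcontents

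\section{Introduction}

For a sequence of normal subgroups $J_n\trianglelefteq G_n$, one can ask for two kinds of stability from the groups $\co_k(J_n)$:
\begin{enumerate}
\item They are \textbf{finitely generated} under the stabilization maps together with the actions of the groups $G_n$.
\item They satisfy a \textbf{polynomial condition} in $n$, such as the two conditions characterized by Bahran \cite{Ba}.
\end{enumerate}
Stability machines such as \cite{MPW}, \cite{MPP} pass from (2) in degrees below $k$ to statements of type (1) in degree $k$. The induction then stops, because (1) does not imply (2). For congruence subgroups of general linear groups, Charney's complexes \cite{Ch} avoid this difficulty, and (2) holds in all degrees \cite{CMNR}, \cite{Ba}.

The Johnson filtrations are the nonabelian counterparts of these congruence subgroups. We prove that their homology satisfies (2) in all degrees, by supplying the passage from (1) to (2).

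\paragraph{Notation.} We write $[n]=\{1,\dots,n\}$ and $(m,n]=[n]-[m]$. The categories $\FI$ and $\OI$ have the sets $[n]$ as objects, with all injections and the increasing injections, respectively, as morphisms. Modules over them take values in abelian groups, and homology is integral unless coefficients are displayed. For an $\OI$-module or $\OI$-group $V$:
\begin{itemize}
\item $V_S$ is its value on a subset $S\subseteq[n]$;
\item the \textbf{truncation} $V_{\geq n_0}$ agrees with $V$ in degrees $n\geq n_0$ and is trivial in lower degrees;
\item the \textbf{shift} $V^{+m}$ is $r\mapsto V_{m+r}$, with morphisms fixing the first $m$ points.
\end{itemize}

\paragraph{Polynomial $\FI$-modules.} By \cite[Theorems A, B and Section 2.4]{Ba}, the following are equivalent for an $\FI$-module:
\begin{itemize}
\item it lies in one of the recursively defined classes $\mathbf{Poly}_1(r,L)$;
\item it lies in one of the classes $\mathbf{Poly}_2(r,M)$;
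\item it is presented in finite degrees.
\end{itemize}
We then call it \textbf{polynomial}. An $\FI$-module with a finitely generated truncation is polynomial.

\paragraph{The two families of groups.} We treat two exact sequences $1\to N\to G\to Q\to1$ of $\OI$-groups.
\begin{itemize}
\item[(F)] $G_n=\Aut(F_n)$, $Q_n=\GL_n(\zz)$ and $N_n=\IA_n$. These are $\FI$-groups.
\item[(S)] $G_n=\Mod(\Sigma_n)$, $Q_n=\Sp_{2n}(\zz)$, and $N_n=\mathcal I_n$ is the Torelli group. Here $\Sigma_n$ is a surface of genus $n$ with one boundary component. It is built by attaching one-holed tori, called \textbf{handles}, along $n$ successive intervals in the boundary of a disc. The disc and the handles indexed by $S\subseteq[n]$ form a subsurface $\Sigma_S$, and these subsurfaces give the $\OI$-structure.
\end{itemize}

\begin{defn}
An $\OI$-subgroup $J\leq N$ is \textbf{co-nilpotent} if each $J_n$ is normal in $G_n$, and there is a $c$ such that $J_n$ contains the term $\gamma_cN_n$ of the lower central series for all large $n$.
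\end{defn}

The main examples are $\gamma_cN$ and the terms
\[
\ker\big(G_n\to\Aut(\pi/\gamma_{c+1}\pi)\big),\qquad \pi=F_n\ \text{ or }\ \pi_1\Sigma_n,
\]
of the \textbf{Johnson filtration}. In case (S), the term with $c=2$ is the \textbf{Johnson kernel} $\mathcal K_n$, which is generated by the separating twists.

\subsection{Automorphism groups of free groups}

In case (F), every co-nilpotent subgroup is an $\FI$-group.

\begin{thmx}\label{thm:free}
Let $J\leq\IA_\bullet$ be co-nilpotent and let $k\geq0$. Then the $\FI$-module $\co_k(J_\bullet)$ is polynomial. Moreover, there are $n_0$ and $e$ such that
\begin{enumerate}
\item $\co_k(J_\bullet)_{\geq n_0}$ is a finitely generated $\FI$-module;
\item $(g_1-1)\cdots(g_e-1)\co_k(J_n)=0$ for all $n\geq n_0$ and all $g_1,\dots,g_e\in\IA_n$.
\end{enumerate}
\end{thmx}

\subsection{Mapping class groups}

Handles can be braided but not permuted, so the general statement for surfaces involves a filtration.

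\begin{thmx}\label{thm:surface}
Let $J\leq\mathcal I_\bullet$ be co-nilpotent and let $k\geq0$. There is an $n_0$ such that
\begin{enumerate}
\item $\co_k(J_\bullet)_{\geq n_0}$ is a finitely generated $\OI$-module;
\item this module has a finite filtration, stable under the mapping class groups, such that the Torelli groups act trivially on each quotient and the permutation matrices make each quotient a finitely generated $\FI$-module.
\end{enumerate}
For the Johnson kernel, $\co_k(\mathcal K_\bullet)$ is itself a polynomial $\FI$-module.
\end{thmx}

\begin{rem}
The closest earlier results are the following.
\begin{itemize}
\item Church and Farb \cite{CF1} conjectured representation stability for the first term $J=N$. Djament discusses a polynomiality conjecture for $\IA_n$ in \cite[Appendix A]{Dj}. Miller, Patzt and Wilson \cite{MPW} proved rational central stability for $\co_2(N)$.
\item Gaifullin \cite{Ga} proved that $\co_k(\mathcal I_n)$ is a finitely generated abelian group for $n\geq k+2$, and that $\co_k(\mathcal I_n;\mathbb Q)$ is representation stable.
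\item For the deeper terms, the stable results in the literature concern $k=1$ or the quotients of the filtration. Dimca, Hain and Papadima \cite{DHP} determined the rational abelianization of the Johnson kernel. Ershov and He \cite{EH} proved that $\co_1(J_n)$ is a finitely generated nilpotent module for large $n$. Church, Ershov and Putman \cite{CEP} proved that $J_n$ itself is finitely generated for large $n$. Generators of bounded support are the subject of \cite{CP}, and the quotients are treated in \cite{Pa}.
\end{itemize}
\end{rem}

\begin{rem}
The truncation is necessary: for example, $\co_2(\IA_3)$ is not finitely generated \cite{BBM}. Some hypothesis on $N/J$ is also necessary, since the kernel of the Magnus representation has infinitely generated abelianization \cite{CF2}. Our proof is not effective. It gives no explicit values for $n_0$, $e$, or the parameters in the polynomial conditions.
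\end{rem}

\subsection{Derived series, Betti numbers and twisted coefficients}

\begin{corx}\label{cor:main}
In both cases \textup{(F)} and \textup{(S)}, the following hold.
\begin{enumerate}
\item Every term of the derived series of $N$ is co-nilpotent. Thus Theorems \ref{thm:free} and \ref{thm:surface} apply to it.
\item Let $J$ be co-nilpotent and $k\geq 0$. For every field $\mathbb F$, the function $n\mapsto\dim_{\mathbb F}\co_k(J_n;\mathbb F)$ is eventually polynomial. A single positive integer annihilates the torsion of $\co_k(J_n)$ for all large $n$.
\item Given $k$ and $c$, for all large $n$ we have $\co_k(N_n;V)=0$ for every nontrivial irreducible representation $V$ of $N_n/\gamma_cN_n$ over any field.
\end{enumerate}
\end{corx}

\subsection{Nilpotent congruence subgroups}

For $c\geq1$ and $\ell\geq2$, consider the finite index subgroups
\[
\Aut(F_n;c,\ell):=\ker\Big(\Aut(F_n)\to\Aut\big(F_n/F_n^{\ell}\,\gamma_{c+1}F_n\big)\Big).
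\]

\begin{thmx}\label{thm:cong}
For every $k\geq0$, the $\FI$-module $\co_k(\Aut(F_\bullet;c,\ell))$ is finitely generated, and hence polynomial.
\end{thmx}

\paragraph{Outline.} We induct on $k$. Section \ref{sec:alg} shows that the inductive hypothesis makes $M=\co_k(J_\bullet)$ finitely generated over $G$. Section \ref{sec:crit} reduces the polynomiality of such a module to a condition on the $0$--$1$ matrices with one nontrivial row or column. Section \ref{sec:app} verifies this condition geometrically.

The idea of combining Minahan's theorem on homologous curves \cite{Mi} with bounded factorizations in $Q_n$ is Gaifullin's \cite{Ga}. Using the $Q_n$-action to make a character nontrivial on many disjointly supported elements comes from \cite{EH} and \cite{CEP}. Our construction for free groups is in the spirit of the parametrized surgery of \cite{GRW}.

\section{Homological algebra of modules over $\OI$-groups}\label{sec:alg}

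\subsection{Modules of finite type}

Let $P$ be an $\OI$-group. A \textbf{$P$-module} is an $\OI$-module $V$ with actions of $P_n$ on $V_n$ such that $V_f(gv)=P_f(g)V_f(v)$ for every morphism $f$. The \textbf{free} modules are the direct sums of the modules $\zz P\otimes\zz\OI([m],-)$; they are projective.

A module is $\FP_k$ if it has a free resolution which is finitely generated in degrees $\leq k$. It has \textbf{finite type} if it is $\FP_k$ for all $k$. We say that $P$ has finite type if the constant module $\zz$ does.

The usual rules for $\FP_k$ in short exact sequences \cite[Proposition 1.4]{Bi} hold with the same proofs. In particular, a bounded below complex whose terms, or whose homology modules, have finite type is quasi-isomorphic to a bounded below complex of finitely generated free modules.

Finitely generated $\OI$-modules are noetherian \cite[Section 7.1]{SS}, so they have finite type over the trivial group. They are closed under tensor products, shifts and truncations.

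\begin{lem}\label{lem:complex}
Let $C$ be a nonnegative complex of finitely generated free $P$-modules.
\begin{enumerate}
\item If $\co_j(C)$ is $\FP_{k-1}$ for all $j\geq1$, then $\co_0(C)$ is $\FP_k$.
\item Suppose $\co_j(C)$ has finite type for $j<k$. For any chain map $D\to C$ from another such complex, the image of $\co_k(D)$ lies in a finitely generated submodule of $\co_k(C)$. In particular, $\co_k(C)$ is finitely generated.
\end{enumerate}
The assertion about images in \textup{(2)} holds even if the terms of $C$ are not finitely generated.
\end{lem}

\begin{proof}
For (1), use the sequences $0\to Z_{j+1}\to C_{j+1}\to B_j\to0$ and $0\to B_j\to Z_j\to\co_j\to0$. Descending induction on $j<k$ shows that $B_j$ is $\FP_{k-1-j}$. Take $j=0$.

For (2), let $D'$ be the homotopy fiber of $D\to\tau_{<k}C$. The homology of $\tau_{<k}C$ has finite type, so we may take $D'$ to be a bounded below complex of finitely generated free modules. The composite $D'\to\tau_{\geq k}C\to\co_k(C)[k]$ is then represented by a homomorphism $D'_k\to\co_k(C)$. Its image is finitely generated. It contains the image of $\co_k(D)$, because $\co_k(D')\to\co_k(D)$ is onto. We have not used that the terms of $C$ are finitely generated. When they are, we can take $D=C$.
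\end{proof}

\begin{lem}\label{lem:type}
Let $P$ be an $\OI$-group.
\begin{enumerate}
\item If $\zz$ is $\FP_k$ over $P$, then so is every $P$-module which is finitely generated as an $\OI$-module.
\item If $K\leq P$ has finite type, then so does the $P$-module $\zz[P/K]$. If moreover $K$ is normal and $P/K$ has finite type, then $P$ has finite type.
\item A finitely generated $\OI$-module has finite type as an $\OI$-group.
\item For finitely generated free groups $B$ and $B'$, the $\OI$-groups $n\mapsto B^n$ and $n\mapsto B'*B^{*n}$ have finite type.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Tensor a resolution of $\zz$ with the given module $V$. If $L$ is a finitely generated free $\OI$-module, then $\zz P\otimes L\otimes V$ with the diagonal action is induced from the finitely generated $\OI$-module $L\otimes V$. So it has finite type, and (1) follows.

(2) Induction from $K$ to $P$ is exact and preserves finitely generated free modules. This gives the first claim. It follows that finitely generated free $P/K$-modules have finite type over $P$, which gives the second.

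(3) Write the module as $A=L/L'$, with $L$ finitely generated and free. The Koszul complex $\zz L\otimes\bigwedge^*L$ resolves $\zz$. Therefore $\zz A\otimes\bigwedge^*L$ is a complex of $A$-modules of finite type whose homology is $\co_j(L')=\bigwedge^jL'$. By (1) and Lemma \ref{lem:complex}(1), if $\zz$ is $\FP_{k-1}$ over $A$, then it is $\FP_k$.

(4) Use the cellular chains on the universal covers of the evident products and wedges of roses.
\end{proof}

\subsection{Coset complexes}

In this section we show that $G$, $N/J$ and $G/J$ have finite type after truncation.

Suppose the structure maps of $P$ are injective. For a $P$-module $V$, let $\mathsf K(V)_n$ be the complex with
\[
\mathsf K_i(V)_n=\bigoplus_{T\subseteq[n],\ |T|=i}\Ind_{P_{[n]-T}}^{P_n}V_{[n]-T},
\]
whose differential is the alternating sum of the maps that delete an element of $T$.

\begin{lem}\label{lem:cube}
Suppose that $P$ has injective structure maps, that each $P_n$ is a group of type $\FP_\infty$, and that for each $i$ we have $\co_i(\mathsf K(\zz)_n)=0$ for large $n$. Then every truncation of $P$ has finite type.
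\end{lem}

\begin{proof}
The hypotheses pass to truncations, so it suffices to treat $P$. Consider the modules $V$ such that each $V_n$ is $\FP_\infty$ over $P_n$, and such that for each $i$ we have $\co_i(\mathsf K(V)_n)=0$ for large $n$. The case $i=0$ shows that such a module is finitely generated.

For the free module on a generator in degree $m$, the complex $\mathsf K_n$ is a sum of augmented chain complexes of simplices with $n-m$ vertices. It is acyclic for $n>m$. Since $\mathsf K$ is exact, our class is closed under taking kernels of surjections from finitely generated free modules. It contains $\zz$.
\end{proof}

\begin{prop}\label{prop:G}
In cases \textup{(F)} and \textup{(S)}, every truncation of $G$ or $Q$ has finite type.
\end{prop}

\begin{proof}
Let $P$ be one of these four $\OI$-groups. It is classical that its structure maps are injective and that its values have type $\FP_\infty$. Let $W(n)$ be the semisimplicial set of destabilizations from \cite{RW}. Its $p$-simplices are as follows.
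\begin{itemize}
\item For $\Aut(F_n)$ and $\GL_n(\zz)$: ordered partial bases of size $p+1$ with a chosen complement.
\item For $\Sp_{2n}(\zz)$: sequences of $p+1$ orthogonal hyperbolic pairs.
\item For $\Mod(\Sigma_n)$: systems of $p+1$ linked pairs of disjoint arcs, attached one pair after another along a boundary interval.
\end{itemize}
The connectivity of $W(n)$ tends to infinity with $n$ \cite[Sections 5.2--5.4 and 5.6]{RW}. The simplices with a given $p$-simplex as their front face form a copy of $W(n-p-1)$, and the same holds for back faces.

The group $P_n$ acts transitively on $W(n)_p$. There is a top simplex whose face indexed by $T\subseteq[n]$ has stabilizer $P_{[n]-T}$. For surfaces, take two arcs in each handle which cut that handle into a disc.

Let $X(n,r)$ be the complex with $X(n,r)_p=\zz\big[\binom{[r]}{p+1}\times W(n)_p\big]$ for $p\geq-1$. Thus the vertices of a simplex carry increasing labels from $[r]$, and the boundary deletes a vertex along with its label. We have $\mathsf K_i(\zz)_n=X(n,n)_{i-1}$. By Lemma \ref{lem:cube}, it suffices to prove that for each $j$ there is an $n(j)$ with
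\[
\co_j(X(n,r))=0\qquad\text{for all }n\geq n(j),\ r\geq j+2 .
\]

Assume this in degrees below $j$, and let $r\geq j+1$. Separating the simplices whose last label is $r+1$ exhibits $X(n,r+1)$ as the cone of a map
\[
\partial\colon\bigoplus_{W(n)_0}X(n-1,r)\to X(n,r).
\]
For large $n$, the inductive hypothesis gives $\co_j(X(n,r+1))=\operatorname{coker}\co_j(\partial)$.

Now consider the double complex $\zz\big[\binom{[r]}{p+1}\times W(n)_{p+q+1}\big]$, with $p,q\geq-1$, in which the first $p+1$ vertices are labelled. For fixed $p$, it is a sum of augmented chain complexes of $W(n-p-1)$. So its total homology vanishes in degrees $\leq j$ for large $n$, independently of $r$. Its other spectral sequence has
\[
E^1_{p,q}=\bigoplus_{W(n)_q}\co_p(X(n-q-1,r)).
\]
The terms with $p<j$ and $p+q\leq j$ vanish for large $n$. Hence $\operatorname{coker}\co_j(\partial)=E^2_{j,-1}=E^\infty_{j,-1}=0$.
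\end{proof}

\paragraph{A common lattice.} Let $U_n$ be the symplectic lattice with basis $a_1,b_1,\dots,a_n,b_n$. In case (S) it is $\co_1(\Sigma_n)$. We let $\GL_n(\zz)$ act in the standard way on the $a_i$ and dually on the $b_i$. In both cases,
\[
\sym_n\leq\GL_n(\zz)\leq Q_n\leq\Sp(U_n).
\]

From now on, $J$ is co-nilpotent, and $n_0\geq3$ is large enough that $\gamma_cN_n\leq J_n$ for $n\geq n_0$.

\begin{prop}\label{prop:quot}
In degrees $\geq n_0$ there are $\OI$-subgroups $N=N^0\geq\cdots\geq N^l=J$, normal in $G$, such that $[N,N^j]\leq N^{j+1}$ and each $Q$-module $N^j/N^{j+1}$ is a quotient of a tensor power of $U$. Consequently $(G/J)_{\geq n_0}$ has finite type, and so does $(N/J)^{+m}$ for every $m\geq n_0$.
\end{prop}

\begin{proof}
In case (F), $\co_1(N_n)=(\zz^n)^*\otimes\bigwedge^2\zz^n$ \cite{Ka}. In case (S), Johnson's theorem \cite{Jo} gives a natural filtration of $\co_1(N_n)$, for $n\geq3$, with quotients $\zz/2$, $U_n/2$, $\bigwedge^2U_n/2$ and $\bigwedge^3U_n$.

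Since $\gamma_jN/\gamma_{j+1}N$ is a quotient of $\co_1(N)^{\otimes j}$, the series $J\gamma_jN$ has a refinement of the required form. Now apply Lemma \ref{lem:type}(2), (3) and Proposition \ref{prop:G}.
\end{proof}

\subsection{Traps}

The following structure lets us bound the translates of a homology class by infinitely many elements of $Q$ at once. It records locally defined lifts of these elements which differ by elements of subgroups of finite type.

\begin{defn}
Let $v\in\co_k(J_m)$, and let $q_r\in Q_{m+r}$ for $r\geq0$. A \textbf{trap} for $v$ and $(q_r)$ consists of the following data:
\begin{itemize}
\item a subgroup $\Lambda\leq J_m$ acting freely on a poset $Z$, such that $|Z|/\Lambda$ is compact and $v$ lies in the image of $\co_k(|Z|/\Lambda)\to\co_k(J_m)$;
\item for each $z\in Z$, an $\OI$-subgroup $K_z\leq N^{+m}$ of finite type;
\item for each $z$ and $r$, a coset $\Phi_{z,r}=K_{z,r}\,\phi\subseteq G_{m+r}$ consisting of lifts of $q_r$.
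\end{itemize}
We require that $K_z$ and $\Phi_{z,r}$ increase with $z$, and that replacing $z$ by $gz$, for $g\in\Lambda$, conjugates both by $g$.
\end{defn}

\begin{prop}\label{prop:trap}
Let $m\geq n_0$, and suppose that $\co_j(J^{+m})$ is a finitely generated $\OI$-module for $j<k$. If $v$ and $(q_r)$ have a trap, then there is a finitely generated $N^{+m}$-submodule $L\subseteq\co_k(J^{+m})$ such that $tv\in L_r$ for every $r$ and every lift $t$ of $q_r$.
\end{prop}

\begin{proof}
Consider the pairs $(z,hK_{z,r})$ with $z\in Z$ and $h\in N_{m+r}$. Order them by the order of $Z$ together with inclusion of cosets. The group $\Lambda$ acts freely by
\[
g\cdot(z,hK_{z,r})=(gz,\,hK_{z,r}\,g^{-1}),
\]
and this action commutes with left multiplication by $N_{m+r}$. Let $\mathcal U_r$ be the quotient of the nerve of this poset by $\Lambda$.

The $p$-chains of $\mathcal U$ form a finite direct sum of modules $\zz[N^{+m}/K_{z_0}]$, one for each $\Lambda$-orbit of chains $z_0<\cdots<z_p$. By Lemma \ref{lem:type}(2), $C_*(\mathcal U)$ can be replaced by a complex of finitely generated free $N^{+m}$-modules.

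Lift its augmentation to a free resolution of $\zz$, and take $J^{+m}$-coinvariants. We obtain a map $D\to C$ of complexes of free $(N/J)^{+m}$-modules, where the terms of $D$ are finitely generated. On homology, it is the map from equivariant homology
\[
\co_*^{J_{m+r}}(\mathcal U_r)\to\co_*(J_{m+r}).
\]
For $j<k$, the module $\co_j(C)$ has finite type by Proposition \ref{prop:quot} and Lemma \ref{lem:type}(1). By Lemma \ref{lem:complex}, the image in degree $k$ lies in a finitely generated submodule $L$.

Let $t$ lift $q_r$. Then $t\Phi_{z,r}^{-1}$ is a left coset of $K_{z,r}$ in $N_{m+r}$. So $\psi(z)=(z,t\Phi_{z,r}^{-1})$ defines a map $|Z|\to\mathcal U_r$. In the quotient by $\Lambda$ we have
\[
\psi(gz)=(gz,\,tg\Phi_{z,r}^{-1}g^{-1})=(z,\,tg\Phi_{z,r}^{-1})=(tgt^{-1})\,\psi(z),
\]
and likewise on chains. Thus $\psi$ is equivariant along conjugation by $t$. It follows that $tv$ lies in the image of $\co_k^{J_{m+r}}(\mathcal U_r)$.
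\end{proof}

\section{A criterion for polynomiality}\label{sec:crit}

\subsection{Small submodules}

Both of our families have the following two properties.
\begin{itemize}
\item $G_{[m]}$ commutes with $G_{(m,n]}$.
\item For each increasing $f\colon[m]\to[n]$, the map $G_f$ is the standard inclusion followed by conjugation by an element $g_f\in G_n$. This element lifts a permutation extending $f$.
\end{itemize}
For surfaces, $g_f$ is obtained by braiding handles.

Call a $G$-module $M$ \textbf{consistent} if $G_{(m,n]}$ fixes the image of $M_m$ in $M_n$, and $M_f$ is the standard map followed by $g_f$. Truncations of $\co_k(J_\bullet)$ are consistent.

We use the subscript $\infty$ for colimits along the standard inclusions. The group $Q_\infty$ permutes the $N_\infty$-submodules of $M_\infty$. For $v\in M_m$, let $\gen v$ be the $N_\infty$-submodule generated by its image. If $M$ is consistent, then $Q_{(m,\infty)}$ fixes $\gen v$.

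\begin{defn}
An $N_\infty$-submodule of $M_\infty$ is \textbf{small} if it is contained in
\[
\sum_{\pi\in\sym_\infty}\pi\big(\gen{v_1}+\cdots+\gen{v_p}\big)
\]
for finitely many elements $v_1,\dots,v_p$.
\end{defn}

By consistency, a finitely generated $N^{+m}$-submodule of $M^{+m}$ generates a small submodule of $M_\infty$.

For a finite set $A$ of indices and $i\notin A$, define two elements of $\GL_\infty(\zz)$ by
\[
\mathsf c_{i,A}\colon a_i\mapsto a_i+\sum_{j\in A}a_j,\qquad\qquad
\mathsf r_{i,A}\colon a_j\mapsto a_j+a_i\quad(j\in A).
\]
Each fixes the vectors $a_j$ not mentioned in its formula.

\begin{thm}\label{thm:crit}
Let $M$ be a consistent module which vanishes below degree $n_0$ and is a finitely generated $(G/J)_{\geq n_0}$-module. Assume the following.
\begin{itemize}
\item[$(*)$] For all $v\in M_m$, $i\leq m$ and $\mathsf e\in\{\mathsf c,\mathsf r\}$, there is an $m'\geq m$ such that $\sum_{r\geq0}\mathsf e_{i,(m',m'+r]}\gen v$ is small.
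\end{itemize}
Then there are $G$-submodules $M=M^0\supseteq\cdots\supseteq M^e$ such that $M^e_n=0$ for large $n$, and each $M^t/M^{t+1}$ is a finitely generated $\FI$-module on which $N$ acts trivially.
\end{thm}

The hypotheses of this theorem are in force for the rest of the section.

\subsection{From rows and columns to the whole group}

\begin{prop}\label{prop:small}
The module $M_\infty$ is small.
\end{prop}

\begin{proof}
Call a subset $X\subseteq Q_\infty$ \textbf{tame} if $\sum_{q\in X}qL$ is small whenever $L$ is small. Finite unions and finite products of tame sets are tame. If $X$ is invariant under conjugation by $\sym_\infty$, it suffices to test the modules $L=\gen v$. Since $M_\infty$ is finitely generated over $G_\infty$, we must show that $Q_\infty$ is tame. Throughout, $v$ denotes an element of $M_m$.

\emph{Step 1: bounded blocks.} Fix a finite subset of some $Q_b$. Let $X$ consist of all products of permutation conjugates of its elements which occupy pairwise disjoint sets of $b$ indices. The factors whose indices avoid $[m]$ fix $\gen v$. At most $m$ factors remain, and up to conjugation by $\sym_{(m,\infty)}$ there are finitely many possibilities for them. So $X$ is tame. In particular, finite sets are tame, and so is the set of diagonal sign matrices.

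\emph{Step 2: the set of all $\mathsf c_{i,A}$ and $\mathsf r_{i,A}$.} After conjugating by $\sym_{(m,\infty)}$, we may assume that $i\leq m+1$. Regard $v$ as an element of $M_{m+1}$, and take $m'$ from $(*)$. Write
\[
\mathsf e_{i,A}=\mathsf e_{i,A\cap[m']}\,\mathsf e_{i,A-[m']}.
\]
The modules $\mathsf e_{i,A-[m']}\gen v$ are permutation translates of those in $(*)$, so their sum is small. The first factor ranges over a finite set. Hence this set is tame.

\emph{Step 3: block elementary matrices.} For disjoint finite sets $A,B$ and an $A\times B$ matrix $Y$, let $e_{AB}(Y)$ be the corresponding block elementary matrix.

Suppose first that $Y$ has entries in $\{0,1\}$. Split off its rows and columns indexed by $[m]$. This writes $e_{AB}(Y)$ as a product of at most $m$ matrices from Step 2 and a last factor that fixes $\gen v$. So these matrices form a tame set. Conjugation by sign matrices shows that their inverses do too.

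Any $Y$ with nonnegative entries is a product $Y'Y''$ of $0$--$1$ matrices, through a new index set $C$ with one element for each unit of each entry of $Y$. Then
\[
e_{AB}(Y)=[e_{AC}(Y'),\,e_{CB}(Y'')].
\]
Every integer matrix is a difference of two nonnegative ones. Hence the set of all block elementary matrices is tame.

\emph{Step 4: the general linear group.} Let $q\in\GL_n(\zz)$ with $n\geq m$. Then $q\gen v=(q\oplus q^{-1})\gen v$. By Whitehead's lemma, $q\oplus q^{-1}$ is a product of six block elementary matrices. So $\GL_\infty(\zz)$ is tame. This finishes case (F).

\emph{Step 5: the symplectic group.} The stabilizer of the span of the $a_i$ is $\mathcal P=\GL_\infty(\zz)\ltimes\{u(Y)\}$. Here $Y$ runs over the symmetric matrices, $u$ is additive, and $\GL_\infty(\zz)$ acts by congruence. After padding with zeros, $Y$ is the difference of
\[
\begin{pmatrix}Y&1\\1&0\end{pmatrix}\oplus(1)\qquad\text{and}\qquad\begin{pmatrix}0&1\\1&0\end{pmatrix}\oplus(1).
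\]
Both forms are odd, indefinite and unimodular, so both are congruent to diagonal forms with entries $\pm1$. Steps 1 and 4 now show that $\mathcal P$ is tame.

Let $\varepsilon$ fix the $a_i$ and negate the $b_i$. Its graph is a Lagrangian summand of $U_n\oplus U_n=U_{2n}$. This graph is the image of the span of the $a_i$ under an element $g$ made of $n$ disjoint copies of one fixed element of $\Sp_4(\zz)$. For $q\in\Sp(U_n)$, the element $q\oplus\varepsilon q\varepsilon$ preserves the graph, so it lies in $g\mathcal Pg^{-1}$. If $n\geq m$, it acts on $\gen v$ as $q$ does. By Step 1, $Q_\infty$ is tame.
\end{proof}

\subsection{Nilpotence}

A \textbf{monomial} in $U_n^{\otimes R}$ is a tensor product of basis vectors. We call it \textbf{squarefree} if no basis vector occurs twice.

\begin{lem}\label{lem:tensor}
For $n>R$, the squarefree monomials generate $U_n^{\otimes R}$ as a $\GL_n(\zz)$-module.
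\end{lem}

\begin{proof}
For a monomial $\mu$, let $n_i$ count its factors with index $i$. We induct on $\sum n_i^2$. Suppose that $a_i$ is repeated, and let $j$ be an unused index. Obtain $\mu'$ by changing one occurrence of $a_i$ to $a_j$. Apply the transformation $a_j\mapsto a_j+a_i$, $b_i\mapsto b_i-b_j$ to $\mu'$.

The result is $\mu$ plus a signed sum of other monomials. Each of these, like $\mu'$, is obtained from $\mu$ by changing some but not all occurrences of the index $i$ to $j$. They all have smaller $\sum n_i^2$. A repeated $b_i$ is treated symmetrically.
\end{proof}

\begin{prop}\label{prop:nil}
Some power of the augmentation ideal $\mathfrak n$ of $N_\infty$ annihilates $M_\infty$.
\end{prop}

\begin{proof}
By Proposition \ref{prop:small}, there are $d$ and $v_1,\dots,v_p\in M_d$ with $M_\infty=\sum_{\pi,i}\pi\gen{v_i}$. Use the series of Proposition \ref{prop:quot}. We prove by induction on $j$ that if $N^j_\infty$ acts trivially on a $G_\infty$-quotient $V$ of $M_\infty$, then $N_\infty$ acts nilpotently on $V$. The case $j=0$ is trivial, and the case $j=l$ is the proposition.

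Suppose $N^{j+1}_\infty$ acts trivially on $V$. Then $A=N^j/N^{j+1}$ acts on $V$ and commutes with $N_\infty$. Fix a surjection $\psi\colon U^{\otimes s}\to A$ of $Q$-modules.

If the indices of a monomial $\mu$ avoid $\pi[d]$, then $\psi(\mu)$ acts trivially on the image of $\pi\gen{v_i}$. Indeed, by equivariance we may take $\pi=1$. Then $\psi(\mu)$ has a representative in $G_{(d,\infty)}$, which fixes $v_i$.

Put $R=2d+1$, and take $n$ large. Let $I$ be the augmentation ideal of the commutative noetherian ring $\zz A_n$. Let $\mathfrak a$ be the annihilator of $V$ in this ring; it is $Q_n$-invariant.

Let $\mu_1\otimes\cdots\otimes\mu_R$ be a squarefree monomial in $(U_n^{\otimes s})^{\otimes R}$. Each index occurs in at most two of the $\mu_t$. So every set of $d$ indices is avoided by some $\mu_t$. It follows that
\begin{equation}\label{eq:ann}
\prod_{t=1}^R\big(\psi(q\mu_t)-1\big)\in\mathfrak a\qquad\text{for all }q\in Q_n .
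\end{equation}
By Lemma \ref{lem:tensor}, these products span $I^R/I^{R+1}$. Hence $I^R\subseteq\mathfrak a+I^{R+1}$.

Next let $\mathfrak p\supseteq\mathfrak a$ be a prime ideal, and let $B$ be the image of $A_n$ in $(\zz A_n/\mathfrak p)^\times$. In each product \eqref{eq:ann}, one factor lies in $\mathfrak p$. By Lemma \ref{lem:tensor}, the surjection $(U_n^{\otimes s})^{\otimes R}\to B^{\otimes R}$ is therefore zero. Since $B$ is a finitely generated abelian group, it is trivial.

Thus $I$ lies in every such $\mathfrak p$, so it is nilpotent modulo $\mathfrak a$. Together with the previous inclusion, this gives $I^R\subseteq\mathfrak a$.

As $R$ does not depend on $n$, the augmentation ideal $I_\infty$ of $A_\infty$ satisfies $I_\infty^RV=0$. As an $N_\infty$-module, each $I_\infty^tV/I_\infty^{t+1}V$ is a quotient of a direct sum of copies of $V/I_\infty V$. The latter is nilpotent by induction.
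\end{proof}

\subsection{Returning to finite rank}

\begin{proof}[Proof of \textbf{Theorem \ref{thm:crit}}]
Choose $e$ with $\mathfrak n^eM_\infty=0$, and let $M^t_n$ be the preimage of $\mathfrak n^tM_\infty$ in $M_n$. By consistency, $M^t$ is a $G$-submodule.

The $Q_\infty$-module $Y=\mathfrak n^tM_\infty/\mathfrak n^{t+1}M_\infty$ is a quotient of $\co_1(N_\infty)^{\otimes t}\otimes(M_\infty/\mathfrak nM_\infty)$. By Proposition \ref{prop:small} and the description of $\co_1(N)$, it is generated over $\sym_\infty$ by finitely many elements, each fixed by some $\sym_{(m,\infty)}$.

Define an $\FI$-module by $W_n=Y^{\sym_{(n,\infty)}}$, and let $W'$ be the submodule generated by these elements. The transition maps of $W$ are injective, and $W/W'$ is a torsion $\FI$-module. The long exact sequence in local cohomology therefore gives an embedding
\[
W/W'\hookrightarrow\co^1_{\mathfrak m}(W').
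\]
Local cohomology modules of finitely generated $\FI$-modules are finitely generated \cite[Theorem E]{LR}. So $W$ is finitely generated. By consistency, $M^t/M^{t+1}$ is an $\FI$-submodule of $W$. It is therefore finitely generated, and $N$ acts trivially on it.

In particular, $M/M^e$ is a finitely generated $\OI$-module. It has finite type over $(G/J)_{\geq n_0}$ by Proposition \ref{prop:quot} and Lemma \ref{lem:type}(1). Since $M$ is finitely generated over this group, so is $M^e$.

Each generator of $M^e$ vanishes in $M_\infty$. For large $n$ it thus vanishes under the standard map to $M_n$, and by consistency under every structure map to $M_n$. Hence $M^e_n=0$ for large $n$.
\end{proof}

\section{Application to the Johnson filtrations}\label{sec:app}

In this section we construct the traps that verify $(*)$, and then prove the main theorems.

\begin{prop}\label{prop:exist}
Let $v\in\co_k(J_m)$, $i\leq m$ and $\mathsf e\in\{\mathsf c,\mathsf r\}$. For some $m'\geq m$, there is a trap for the image of $v$ in $\co_k(J_{m'})$ and the sequence $q_r=\mathsf e_{i,(m',m'+r]}$.
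\end{prop}

\subsection{Traps for free groups}

\begin{proof}[Proof of Proposition \ref{prop:exist} in case \textup{(F)}]
Let $x_1,x_2,\dots$ be the free generators, and put $F=F_m$ and $\Lambda=J_m$. The class $v$ is carried by a finite simplicial complex $Z_0$ mapping to $B\Lambda$. Let $\tilde Z$ be the associated principal $\Lambda$-cover.

\medskip\noindent\textbf{The case $\mathsf e=\mathsf r$.} Take $m'=m$. Assign to the vertices $z$ of $\tilde Z$, equivariantly, elements $u_z\in F$ with the same abelianization as $x_i$. Let $\phi_z$ send $x_j$ to $x_ju_z$ for $j\in(m,m+r]$, and fix $F$. It lifts $q_r$.

For a simplex $s$, let $B_s\leq[F,F]$ be generated by the elements $u_zu_{z'}^{-1}$ with $z,z'\in s$. Let $K_{s,r}\cong B_s^{\,r}$ consist of the automorphisms that fix $F$ and multiply each $x_j$, $j>m$, on the right by an element of $B_s$. The $\OI$-group $K_s$ has finite type by Lemma \ref{lem:type}(4). The coset $K_{s,r}\phi_z$ does not depend on $z\in s$. These data form a trap on the face poset of $\tilde Z$.

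\medskip\noindent\textbf{The case $\mathsf e=\mathsf c$.} Let $\mu\colon F\to\zz$ be the exponent sum of $x_i$. It is $\Lambda$-invariant.

\emph{Step 1: a family of trees.} The spine of Auter space is a contractible simplicial complex with an $\Aut(F)$-action \cite{HV}. Its vertices are certain free cocompact $F$-trees with a base vertex $*$, and its simplices are chains of equivariant collapses. After subdividing $Z_0$, choose an equivariant simplicial map $z\mapsto T_z$ from $\tilde Z$ to the spine.

Equivariantly in $z$, choose a real function $f_z$ on the vertices of $T_z$ with
\[
f_z(*)=0,\qquad f_z(up)=f_z(p)+\mu(u)\quad(u\in F).
\]
For a point $\xi=\sum t_zz$ of $\tilde Z$, let $T_\xi$ be the largest of the trees $T_z$ with $t_z>0$. Give it the metric which is the $t_z$-weighted sum of their pulled back edge metrics. Put $f_\xi=\sum t_zf_z$ on vertices, and extend affinely over edges.

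\emph{Step 2: cuts and new generators.} If $\theta\in(0,1)$ and no vertex of $T_\xi$ has its value in $\theta+\zz$, call $f_\xi^{-1}(\theta+\zz)$ a \textbf{cut}. It consists of finitely many free $F$-orbits. Under a small change of $\xi$ and $\theta$, the new edges miss the cut. So the cut points, and the way they separate the tree, remain the same.

We can therefore cover $Z_0$ by finitely many evenly covered open sets $O_\alpha$, with distinct numbers $\theta_\alpha$, such that $\theta_\alpha$ defines a constant cut over each sheet above $O_\alpha$. Choose piecewise linear functions $\rho_\alpha\colon Z_0\to[0,1]$, supported in $O_\alpha$, with $\max_\alpha\rho_\alpha=1$. Call $\alpha$ \textbf{active} at $\xi$ if $\rho_\alpha(\xi)=1$.

For each $\alpha$ and each $F$-orbit in its cut, introduce a new generator $y_j$; we say that $j$ belongs to $\alpha$. Choose a point $c_j$ of this orbit with $f_\xi(c_j)=\theta_\alpha$. Make this choice over one sheet, and transport it by $\Lambda$.

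Let $p_j=p_j(\xi)$ be the point a fraction $\rho_\alpha(\xi)$ of the way along the geodesic from $*$ to $c_j$. Outside $O_\alpha$, put $p_j=*$. Thus $p_j$ varies continuously with $\xi$, and $p_j=c_j$ whenever $\alpha$ is active.

Identify the $y_j$ with $x_{m+1},\dots,x_{m'}$; this defines $m'$. Let $E_r$ be the free group on $x_{m'+1},\dots,x_{m'+r}$.

\emph{Step 3: the lifts.} Fix $\xi$ and an active $\alpha$. For each $p_l$ lying on the cut of $\alpha$, choose whether to regard it as just above or just below the cut.

Let $w\in E_r$. Label the cut point $uc_j$, where $u\in F$ and $j$ belongs to $\alpha$, by
\[
uy_j^{-1}wy_ju^{-1}.
\]
For a point $p$, let $\kappa(p)$ be the ordered product of the labels crossed by the geodesic from $*$ to $p$. A label has exponent $+1$ at an upward crossing and $-1$ at a downward one. Let $h(p)$ be the sum of these exponents; away from the cut it equals $\lceil f_\xi(p)-\theta_\alpha\rceil$. Define $\phi^w$ to fix $E_r$ and to satisfy
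\begin{equation}\label{eq:phi}
\phi^w(u)=\kappa(u*)\,u\quad(u\in F),\qquad\qquad
\phi^w(y_l)=w^{h(p_l)}\,y_l\,\kappa(p_l)^{-1}.
\end{equation}

This is an endomorphism of $F_{m'+r}$, because $\kappa(uu'*)=\kappa(u*)\,u\,\kappa(u'*)\,u^{-1}$. On the abelianization, it sends $[u]$ to $[u]+\mu(u)[w]$ and fixes each $[y_l]$. So for $w_r=x_{m'+1}\cdots x_{m'+r}$, it induces $q_r$. If $l$ belongs to $\alpha$, the side chosen for $p_l=c_l$ does not affect \eqref{eq:phi}; we take it to be below.

Let $\Psi_\xi$ be the finite nonempty set of all the families $\phi=(\phi^w)_w$ obtained in this way at $\xi$. By construction, $\Psi_{g\xi}=g\Psi_\xi g^{-1}$ for $g\in\Lambda$. Moreover,
\begin{equation}\label{eq:semi}
\Psi_{\xi'}\subseteq\Psi_\xi\qquad\text{for all $\xi'$ near $\xi$.}
\end{equation}
Indeed, an inactive index stays inactive nearby. A point $p_l$ off a cut stays off it, and a point on a cut can only move to one of the two sides already allowed.

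\emph{Step 4: comparing the lifts.} Fix $\xi$. Enlarge the graph $T_\xi/F$ by an edge $\eta_l$ from the base vertex to the image of $p_l$, for each $l$. Identify its fundamental group with $F_{m'}$, letting $y_l$ be $\eta_l$ followed by the image of the geodesic from $p_l$ to $*$.

Formula \eqref{eq:phi} then has the following meaning. The map $\phi^w$ prefixes $\eta_l$ with $w^{h(p_l)}$. For $j$ belonging to $\alpha$, it also inserts $\eta_j^{-1}w\eta_j$ whenever a path crosses the image of $c_j$ upwards.

The edges $\eta_j$ belonging to active indices have distinct endpoints, so they form a tree. Collapse it. All active cut points now lie at the base vertex, and the graph is a wedge of \textbf{pieces} of two kinds:
\begin{itemize}
\item a \textbf{loop} for each remaining edge $\eta_l$ that ended on an active cut;
\item a \textbf{band} for each open arc into which the active $\theta_\alpha$ divide $\mathbb R/\zz$. It consists of the part of $T_\xi/F$ over this arc, together with the edges $\eta_l$ ending there.
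\end{itemize}

On this wedge, $\phi^w$ just inserts a power of $w$ at each half-edge at the base vertex. In particular, it is an automorphism. The exponent is the value of $h$ at a point lying over the piece that contains the half-edge. This point is $*$, or a translate of some $p_l$, or a point adjacent to some $c_j$. Apart from the choice of sides, it does not depend on $\phi$.

For $\phi,\phi'\in\Psi_\xi$, the difference $h-h'$ is $F$-invariant and constant over each piece. It vanishes over the band containing $0\in\mathbb R/\zz$. So $\phi^w(\phi'^w)^{-1}$ conjugates the fundamental group of each piece by a power of $w$, and fixes that of the band containing $0$.

Every other piece can be conjugated by $w^{\pm1}$ on its own. For a loop $\eta_l$, change only the side of $p_l$. For the band between consecutive active numbers $\theta_\alpha<\theta_\beta$, compare $\alpha$ with all sides chosen below and $\beta$ with all sides chosen above.

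Let $K_{\xi,r}$ be generated by all $\phi^w(\phi'^w)^{-1}$ with $\phi,\phi'\in\Psi_\xi$ and $w\in E_r$. We have shown that it consists of the automorphisms that conjugate these free factors independently by elements of $E_r$. Hence $K_\xi\leq N^{+m'}$ is a finite direct power of the $\OI$-group $E$. It has finite type by Lemma \ref{lem:type}.

\emph{Step 5: the trap.} By \eqref{eq:semi} and compactness, $\Psi_\xi$ takes finitely many values on each simplex of $\tilde Z$. Each value is taken on a semialgebraic set. Retriangulate $Z_0$ so that $\Psi_\xi$ is constant on the open simplices of $\tilde Z$, and order the simplices by reverse inclusion. By \eqref{eq:semi}, the groups $K_\xi$ and the cosets $K_{\xi,r}\,\phi^{w_r}$, for $\phi\in\Psi_\xi$, increase along this poset. They form a trap.
\end{proof}

\subsection{The complex of homologous arcs}

Choose points $o,o'$ on the boundary of the central disc of $\Sigma_n$. They divide $\partial\Sigma_n$ into a left and a right arc. We arrange that all handles are attached along the left one.

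Fix a basis vector $x$ of $U_m$. For $n\geq m$, let $\mathcal A_n$ be the complex whose vertices are the isotopy classes of arcs from $o$ to $o'$ with class $x$ in $\co_1(\Sigma_n,\partial\Sigma_n)\cong U_n$. Its simplices are the systems of such arcs with disjoint interiors. In this section we prove that $\mathcal A_\infty$ is acyclic.

We use two known results.
\begin{itemize}
\item The complex of curves in a fixed primitive homology class of a closed surface of genus $n$ is $(n-3)$-acyclic \cite[Theorem A]{Mi}. The same holds for the corresponding complex $\mathcal C_n$ of curves of class $x$ in $\Sigma_n$, because the fibers of the capping map on curve complexes are trees \cite[Section 7]{KLS}.
\item Mark points on two different boundary components of a connected surface of genus $h$. The complex of systems of arcs joining these points and having connected complement is at least $(2h-2)$-connected. This is due to Harer; see \cite[Theorem 4.8]{Wa}.
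\end{itemize}

We also use a standard double complex. Suppose two simplicial complexes $X,Y$ have a relation of disjointness between their simplices which passes to faces. Write $Y_\sigma\subseteq Y$ and $X_\tau\subseteq X$ for the subcomplexes disjoint from simplices $\sigma$ of $X$ and $\tau$ of $Y$. If $Y$ and all the $Y_\sigma$ are acyclic, the chains on disjoint pairs give a spectral sequence
\begin{equation}\label{eq:ss}
E^1_{p,q}=\bigoplus_{\dim\tau=p}\widetilde\co_q(X_\tau)\ \Longrightarrow\ \widetilde\co_{p+q}(X),\qquad p\geq0 .
\end{equation}

Let $W$ be a compact connected oriented surface. Suppose one boundary component is divided into left and right arcs by points $o,o'$, and let $\delta$ be another boundary component. Consider the arcs from $o$ to $o'$ which, together with the right boundary arc, cut off a subsurface whose only other boundary component is $\delta$. Boundary parallel arcs are allowed. These arcs form a complex under disjointness.

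Let $\mathcal S(W)$ be the colimit of these complexes as handles are attached to $W$ along the left arc, near $o'$.

\begin{lem}\label{lem:split}
The complex $\mathcal S(W)$ is acyclic.
\end{lem}

\begin{proof}
We prove that $\widetilde\co_t(\mathcal S(W))=0$ for all $W$, by induction on $t\geq-1$ and then on the number of boundary components. If there are only two components, then at each finite stage the arc parallel to the left boundary is a cone point.

Otherwise, mark a point on a third boundary component and a point on the left arc near $o$. Let $Y$ be the colimit of Harer's complexes for these points. It is acyclic.

For a simplex $\sigma$ of $\mathcal S(W)$, the subcomplex $Y_\sigma$ is the corresponding colimit for the part of $W$ to the left of $\sigma$. This part contains both marked points and receives the new handles. So $Y_\sigma$ is acyclic.

For a simplex $\tau$ of $Y$, we have $\mathcal S(W)_\tau=\mathcal S(W')$, where $W'$ is obtained by cutting a finite stage along $\tau$. If $\tau$ is a vertex, then $W'$ has one boundary component fewer than $W$. So every term of total degree $t$ in \eqref{eq:ss} vanishes by one of the two inductive hypotheses.
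\end{proof}

\begin{prop}\label{prop:arcs}
The complex $\mathcal A_\infty$ is acyclic.
\end{prop}

\begin{proof}
Apply \eqref{eq:ss} with $X=\mathcal A_\infty$ and $Y=\mathcal C_\infty$. The complex $Y$ is acyclic. Each $Y_\sigma$ is a cone: its apex is the curve parallel to the union of the rightmost arc of $\sigma$ and the right boundary arc.

Let $\tau$ be a simplex of $\mathcal C_n$. The component $W$ of its complement that contains $\partial\Sigma_n$ has exactly two other boundary components, of classes $x$ and $-x$. An arc of class $x$ in $W$ has zero intersection number with every closed curve in $W$, so it separates $W$. Its right side contains exactly one of these two components, and the sign of $x$ determines which. Call that component $\delta$.

Conversely, every arc cutting off $\delta$ in this way has class $x$. So $X_\tau=\mathcal S(W)$, which is acyclic by Lemma \ref{lem:split}.
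\end{proof}

\subsection{Traps for surfaces}

\begin{proof}[Proof of Proposition \ref{prop:exist} in case \textup{(S)}]
Write $t_y(u)=u+(u\cdot y)y$ for the transvection along $y$, where $a_j\cdot b_j=1$. For any $m'$ we have $q_r=t_{x+w}\,t_x^{-1}t_w^{-1}$, with
\[
(x,w)=\Big(b_i,\sum_{j\in(m',m'+r]}a_j\Big)\ \text{ if }\mathsf e=\mathsf c,
\qquad
(x,w)=\Big(a_i,\sum_{j\in(m',m'+r]}b_j\Big)\ \text{ if }\mathsf e=\mathsf r .
\]
Use this $x$ to define $\mathcal A_n$.

By Proposition \ref{prop:arcs}, $\co_k^{J_\infty}(\mathcal A_\infty)=\co_k(J_\infty)$. So for some $n$, the image of $v$ in $\co_k(J_n)$ lifts to $\co_k^{J_n}(\mathcal A_n)$. Put $\Lambda=J_n$. Carrying this lift on a finite complex and applying simplicial approximation, we obtain a free cocompact $\Lambda$-complex $\tilde Z$ whose quotient carries $v$, together with an equivariant simplicial map $\tilde Z\to\mathcal A_n$.

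Put $m'=n+1$. It suffices to construct groups $K_\sigma$ and cosets $\Phi_{\sigma,r}$ for the simplices $\sigma$ of $\mathcal A_n$. We then pull them back to the face poset of $\tilde Z$.

\emph{The groups.} Let $\sigma$ have $p+1$ arcs. As they are homologous, consecutive arcs bound subsurfaces $R_1,\dots,R_p$, each of positive genus and with one boundary component. Let $Y_{\sigma,r}\subseteq\Sigma_{m'+r}$ be the union of the last $r$ handles and a regular neighborhood of $\sigma\cup\partial\Sigma_{m'}$ in $\Sigma_{m'}$.

Its complement consists of the $R_j$ and one further component, which contains the genus of the handle with index $m'$. None of these is a disc or an annulus. So $\Mod(Y_{\sigma,r})$ is a subgroup of $G_{m'+r}$ \cite[Theorem 3.18]{FM}.

Obtain $\widehat Y_{\sigma,r}$ by capping the circles $\partial R_j$ with discs, and put
\[
K_{\sigma,r}=\ker\big(\Mod(Y_{\sigma,r})\to\Mod(\widehat Y_{\sigma,r})\big).
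\]
By the Birman exact sequence \cite[Section 4.2]{FM}, $K_\sigma$ is an iterated extension of $p$ disc-pushing groups, naturally in $r$. Each is a central extension by $\zz$ of an $\OI$-group $r\mapsto B'*F_2^{*r}$, with $B'$ free of finite rank. So $K_\sigma$ has finite type by Lemma \ref{lem:type}.

The group $K_{\sigma,r}$ is generated by the twists about the $\partial R_j$ and the pushes of these circles along simple loops. As each $\partial R_j$ is separating, these elements lie in the Torelli group.

If $\sigma\subseteq\sigma'$, the inclusion $Y_{\sigma,r}\subseteq Y_{\sigma',r}$ extends over the capping discs. Hence $K_\sigma\leq K_{\sigma'}$.

\emph{The cosets.} For a single arc $\alpha$, the surface $Y_{\alpha,r}$ consists of a collar, one band and $r$ handles. It is the image of a fixed model surface $Y_r$ under an embedding $\iota_\alpha$. This embedding is determined up to isotopy by $\alpha$ and the requirement that it be the identity on $\partial\Sigma_{m'}$ and on the last $r$ handles. We have $\iota_{g\alpha}=g\iota_\alpha$ for $g\in\Lambda$.

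The map that $\iota_\alpha$ induces on homology does not depend on $\alpha$. The classes $x$, $w$ and $x+w$ come from simple closed curves in $Y_r$. So a product of three twists gives an element $\zeta_r\in\Mod(Y_r)$ such that $\phi_\alpha=(\iota_\alpha)_*\zeta_r$ lifts $q_r$ for every $\alpha$.

The arcs of $\sigma$ become isotopic in $\widehat Y_{\sigma,r}$. Hence $\phi_\alpha\phi_{\alpha'}^{-1}\in K_{\sigma,r}$ for $\alpha,\alpha'\in\sigma$. The coset $\Phi_{\sigma,r}=K_{\sigma,r}\phi_\alpha$ is therefore independent of $\alpha\in\sigma$. It increases with $\sigma$ and is equivariant, as required.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of \textbf{Theorems \ref{thm:free} and \ref{thm:surface}}]
We induct on $k$; the case $k=0$ is trivial. Choose $n_0$ so large that $\co_j(J_\bullet)_{\geq n_0}$ is a finitely generated $\OI$-module for all $j<k$. Replace $G$ and $J$ by their truncations at $n_0$.

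By Proposition \ref{prop:G}, $\zz$ has a resolution by finitely generated free $G$-modules. Its $J$-coinvariants form a complex of finitely generated free $G/J$-modules with homology $\co_*(J)$. The homology in degrees $j<k$ has finite type, by Proposition \ref{prop:quot} and Lemma \ref{lem:type}(1). By Lemma \ref{lem:complex}(2), $M=\co_k(J)$ is a finitely generated $G/J$-module.

The module $M$ is consistent. It satisfies $(*)$ by Propositions \ref{prop:exist} and \ref{prop:trap}. So Theorem \ref{thm:crit} applies. After increasing $n_0$, we obtain a finite filtration of $M$ whose quotients are finitely generated $\FI$-modules with trivial $N$-action. This completes the induction and proves Theorem \ref{thm:free}, as well as (1) and (2) of Theorem \ref{thm:surface}.

It remains to give $\co_k(\mathcal K_\bullet)$ an $\FI$-structure extending its $\OI$-structure. Choose a parametrized one-holed torus in the interior of each handle. Every permutation lifts to a mapping class which permutes these parametrized tori, and the elements $g_f$ can be chosen of this form.

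Two such lifts differ by a mapping class of the planar complement of the tori. This is a product of separating twists, so it acts trivially on $\co_k(\mathcal K_n)$. Thus $\sym_n$ acts on $\co_k(\mathcal K_n)$, and $\sym_{(m,n]}$ fixes the image of $\co_k(\mathcal K_m)$. This defines the $\FI$-structure. It is polynomial by (1).
\end{proof}

\begin{proof}[Proof of \textbf{Corollary \ref{cor:main}}]
(1) Suppose $\gamma_cN_n\leq J_n$ for large $n$. The case $k=1$ of the theorems gives an $e$ with $\gamma_{c+e}N_n\leq[J_n,J_n]$ for large $n$. So $[J,J]$ is co-nilpotent, and we can iterate.

(2) By universal coefficients and noetherianity, a truncation of $\co_k(J_\bullet;\mathbb F)$ is a finitely generated $\OI$-module over $\mathbb F$. Its dimension is eventually polynomial \cite[Section 7.1]{SS}. The torsion subgroups of $\co_k(J_\bullet)_{\geq n_0}$ form a finitely generated $\OI$-submodule, so one positive integer annihilates them all.

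(3) Let $j<c$ be maximal such that $\gamma_jN_n$ acts nontrivially on $V$, and put $J=\gamma_{j+1}N$. Some central element $z$ of $N_n/J_n$ acts nontrivially on $V$. By Schur's lemma, $z-1$ is invertible on $V$. Hence $\co_*(N_n/J_n;V)=0$.

For $n$ large in terms of $k$ and $c$, the group $N_n$ acts nilpotently on $\co_q(J_n;\mathbb F)$ for all $q\leq k$ and all fields $\mathbb F$. Thus $\co_q(J_n;V)$ has a finite filtration whose quotients are direct sums of copies of $V$. The Hochschild--Serre spectral sequence gives $\co_k(N_n;V)=0$.
\end{proof}

\section{Application to congruence subgroups}

\begin{proof}[Proof of \textbf{Theorem \ref{thm:cong}}]
Put $P_n=\Aut(F_n;c,\ell)$ and $J_n=P_n\cap\IA_n$. Then $J$ contains the $c$-th term of the Johnson filtration, so it is co-nilpotent.

The image of $P_n$ in $\GL_n(\zz)$ is normal and lies in the level $\ell$ subgroup $\GL_n(\zz,\ell)$. It contains the $\ell$-th powers of the elementary matrices, and also the sign matrices when $\ell=2$. For $n\geq3$, these powers normally generate $\SL_n(\zz,\ell)$ \cite{Me}. So in degrees $n\geq3$ there is an exact sequence
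\[
1\to J\to P\to\GL_\bullet(\zz,\ell)\to1 .
\]

For $\GL_\bullet(\zz,\ell)$, the complex $\mathsf K(\zz)_n$ is, up to a shift, the augmented chain complex of the complex of split partial bases modulo $\ell$. Its range of acyclicity tends to infinity by Charney's theorem \cite{Ch}; see \cite[Sections 6 and 7]{CMNR}. By Lemma \ref{lem:cube}, $\GL_\bullet(\zz,\ell)$ has finite type.

Choose $n_0\geq 3$ as in Theorem \ref{thm:free} for all degrees $q\leq k$. A resolution of $\zz$ by finitely generated free modules shows that
\[
\co_p\big(\GL_\bullet(\zz,\ell);\,\co_q(J_\bullet)_{\geq n_0}\big)
\]
is a subquotient of a finite sum of modules $\zz\OI([m],-)\otimes\co_q(J_\bullet)_{\geq n_0}$. It is therefore a finitely generated $\OI$-module. By the Hochschild--Serre spectral sequence, so is $\co_k(P_\bullet)_{\geq n_0}$.

Finally, each $P_n$ has finite index in $\Aut(F_n)$. So the remaining groups $\co_k(P_n)$, for $n<n_0$, are finitely generated.
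\end{proof}

\end{document}
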